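\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\EE}{\mathbb E}
\newcommand{\bA}{\mathbb A}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\CPb}{\overline{\mathbb{CP}}{}^2}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cV}{\mathcal V}
\newcommand{\cX}{\mathcal X}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fg}{\mathfrak g}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\reg}{\mathrm{reg}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Loc}{Loc}
\DeclareMathOperator{\sign}{sign}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
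\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\title{Four-manifolds with $b^+>1$ are of Kronheimer--Mrowka simple type}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{$4$-manifolds, Donaldson invariants, simple type, non-abelian monopoles}

\begin{document}

\begin{abstract}
We prove that the Donaldson invariants of every closed oriented smooth four-manifold with $b^+>1$ satisfy $D^w_X((x^2-4)z)=0$. This is the simple type conjecture for Donaldson invariants, with no hypothesis on the fundamental group. The proof uses localisation on moduli spaces of $U(3)$-monopoles and of $SO(3)$-monopoles. It needs no gluing theory for their lower Uhlenbeck strata.

\noindent There are two immediate consequences: \\
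\noindent $\bullet$~The structure theorem and the adjunction inequality of Kronheimer and Mrowka hold for all four-manifolds with $b_1=0$ and odd $b^+>1$. \\
\noindent $\bullet$~The relation $\hat\beta^2=64$ holds on Mu\~noz's effective Fukaya--Floer homology of $\Sigma\times S^1$, in every genus.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:1}

Let $X$ be a closed, connected, oriented, smooth $4$-manifold with $b^+>1$. Its Donaldson invariants are linear maps
$$
 D^w_X:\bA(X)=\Sym^*(H_0(X)\oplus H_2(X))\otimes{\textstyle\bigwedge^*}H_1(X)\to\RR,\qquad w\in H^2(X;\ZZ).
$$
Homology and cohomology have real coefficients unless we say otherwise. Let $x\in H_0(X)$ be the class of a point. The manifold is of {\bf simple type} if $D^w_X((x^2-4)z)=0$ for all $w$ and $z$. Under this hypothesis, and for $b_1=0$, Kronheimer and Mrowka~\cite{KM} showed that the invariants are determined by finitely many cohomology classes and rational numbers (see also~\cite{FS2}). They verified the hypothesis for many manifolds and asked whether it always holds. The question appears as problem 4.131 in Kirby's list~\cite{Ki}.

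The best general result is due to Mu\~noz~\cite{Mu1}. He used the Fukaya--Floer homology of $\Sigma\times S^1$ to prove that $X$ is of {\bf finite type}, which means that some power $(x^2-4)^n$ annihilates the invariants. The simply connected case was also obtained by Fr{\o}yshov~\cite{Fr} and Wieczorek~\cite{Wie}, and the possible shape of the invariants for $n>1$ was studied in~\cite{Mu2}. The bound on $n$ in~\cite{Mu1} grows with the genus of an embedded surface, and so does the nilpotency order of the corresponding operator on the Floer homology of $\Sigma\times S^1$~\cite{ChS}. We prove that one can always take $n=1$.

\begin{thm}
\label{thm:main}
Every closed, connected, oriented, smooth $4$-manifold with $b^+>1$ is of simple type.
\end{thm}

Witten's conjecture~\cite{Wi} relates this question to the analogous one for Seiberg--Witten invariants. Pidstrigach and Tyurin~\cite{PT} and Okonek and Teleman~\cite{OT} proposed to compare the two theories through $SO(3)$-monopoles. Feehan and Leness~\cite{FL2,FL3} showed in this way that, for $b_1=0$, Seiberg--Witten simple type implies Witten's conjecture, assuming a hypothesis on gluing maps. For complex projective surfaces the comparison was made in~\cite{GNY}. Seiberg--Witten simple type holds for symplectic manifolds~\cite{Ta}, and modulo $2$ under topological conditions~\cite{KNY}. Here we assume neither the gluing hypothesis nor Seiberg--Witten simple type. The proof has three steps.

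The first step concerns a moduli space of non-abelian monopoles with a circle action. Its fixed loci have the form $M\times\Sym^l X$, where $M$ is a moduli space of abelian monopoles. We show that such a locus contributes to the localisation formula by the integral over $M$ of a universal cohomology class (theorem~\ref{thm:univ}). For $l>0$ we never compute this class. Its existence follows from having enough perturbations to turn any abelian configuration into a solution. Our perturbations are a variant of the holonomy perturbations of~\cite{FL1,Kr}, with parallel transport replaced by a resolvent.

The second step applies this to $U(3)$-monopoles with three spinors, and shows that the degree two class $U$ annihilates all Seiberg--Witten invariants (theorem~\ref{thm:sw}). Moduli spaces with several spinors are usually not compact~\cite{HW}. We obtain compactness by twisting the spinors with line bundles of large anti-self-dual curvature. Localisation with respect to a torus rotating the spinors appears for abelian monopoles in~\cite{DGP}, and its algebraic counterpart is localisation on Quot schemes~\cite{OP}. The unwanted fixed loci are removed by a large perturbation in the style of~\cite{Ta}; compare Zentner's vanishing results for $U(n)$-monopoles~\cite{Ze}.

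The third step uses $SO(3)$-monopoles. A theorem of Ruberman~\cite{Ru1,Ru2} recovers the Donaldson invariants from a one-parameter family on a stabilisation of $X$. The stabilisation has many diffeomorphisms. As in~\cite{FMM}, these force each universal class to be a polynomial in the intersection form and one linear form. Such an expression is compatible with the blow-up formula of Fintushel and Stern~\cite{FS} only if $x^2-4$ acts as zero.

Section~\ref{sec:2} collects the facts that we need about the two invariants. In sections~\ref{sec:3} and~\ref{sec:4} we construct the moduli spaces and integrate over them. The three steps occupy sections~\ref{sec:5}, \ref{sec:6} and~\ref{sec:7}, and section~\ref{sec:8} gives the applications.

\section{Review of Donaldson and Seiberg--Witten invariants}
\label{sec:2}

Throughout this section $b^+(X)>1$, and a homology orientation is fixed.

\subsection{Donaldson invariants}
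\label{subsec:don}
We follow~\cite[section 2]{KM}. One uses a $U(2)$-bundle with $c_1=w$, gauge transformations of determinant one, and the classes $\mu(a)=-\frac14p_1/a$. Suppose that $w$ is odd on an embedded sphere, so that there are no flat connections. To evaluate $D^w_X(a_1\cdots a_k)$, one chooses cycles in general position and open sets $O_i$ containing them, on which irreducible instantons stay irreducible. One also chooses geometric representatives $\cV_i$ of $\mu(a_i)$ in the space of irreducible connections over $O_i$. Consider the ideal instantons which, for each $i$, either lie in $\cV_i$ or have a bubble in $\overline O_i$. For generic choices they are finitely many regular points of the top stratum, at which the $\cV_i$ meet transversely. The invariant is their algebraic count.

\begin{thm}[\cite{FS}]
\label{thm:FS}
Let $e$ be the exceptional class of $X\#\CPb$. For $z\in\bA(X)$,
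$$
 D^{w+e}_{X\#\CPb}(z\exp(te))=D^w_X\big(z\exp(-xt^2/6)\,\sigma(t)\big),
$$
where $\sigma$ is the Weierstrass sigma function with $g_2=4(x^2/3-1)$ and $g_3=(8x^3-36x)/27$.
\end{thm}

The proof takes place near embedded spheres and does not involve $\pi_1(X)$. The formula is used in this generality in~\cite[section 7]{Mu1}. We note that
\begin{equation}
\label{eqn:disc}
 g_2^3-27g_3^2=16(x^2-4),
\end{equation}
and that $\sigma(t)=\exp(-t^2/6)\sinh t$ when $x=2$.

\subsection{Seiberg--Witten invariants}
For a spin$^c$ structure $\fs$, let $\cB_\fs$ be the space of configurations with non-zero spinor, modulo gauge. It has the weak homotopy type of the product of $\CP^\infty$ and a torus, and $H^*(\cB_\fs)=\RR[U]\otimes\bigwedge^*H_1(X)$. We regard the Seiberg--Witten invariant as the class $[M_\fs]\in H_{d(\fs)}(\cB_\fs)$ of the moduli space, where
$$
 d(\fs)=\tfrac14\big(c_1(\fs)^2-2\chi(X)-3\sign(X)\big).
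$$
It is non-zero for only finitely many $\fs$.

\begin{prop}[{\cite[proposition 2.2 and theorem 3.2]{OS}}]
\label{prop:OS}
\mbox{}
\begin{enumerate}
\item Let $\tilde\fs$ be a spin$^c$ structure on $X\#\CPb$ which restricts to $\fs$ on $X$ and has $(c_1(\tilde\fs)\cdot e)^2=1+8k$. Then $[M_{\tilde\fs}]=\pm U^k\cap[M_\fs]$.
\item Let $X'$ be obtained by surgery on a loop whose class $\gamma$ is primitive modulo torsion. Let $\fs'$ be a spin$^c$ structure on $X'$ which agrees with $\fs$ away from the loop. Then $\la\gamma a,[M_\fs]\ra=\pm\la a,[M_{\fs'}]\ra$ for all $a$.
\end{enumerate}
\end{prop}

\subsection{Invariants of a mapping torus}
\label{subsec:torus}
Let $N_0=\CP^2\#2\CPb$, with the standard basis of its homology. Let $f_0$ be Ruberman's diffeomorphism~\cite{Ru1}, the composition of the reflections in spheres representing $(1,1,1)$ and $(1,-1,1)$. It is the identity on a ball. Its action on homology is unipotent, and fixes only the multiples of the null vector $(1,0,1)$. So every characteristic vector has an infinite orbit.

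Let $Y$ have $b^+>1$ and let $w_Y\in H^2(Y;\ZZ)$ be odd on an embedded sphere. Put $Z=Y\#N_0$, $f=\mathrm{id}\#f_0$ and $w_Z=w_Y+(1,1,1)$. Then $f$ preserves $w_Z$ modulo $2$ and preserves the orientation of the instanton moduli spaces~\cite{Ru1}. The mapping torus of $f$ is a family of copies of $Z$ over the circle. For $\zeta\in\bA(Y)$, we define $D_f(\zeta)$ by applying the procedure of subsection~\ref{subsec:don} to the parametrised moduli space of this family, with the sets $O_i$ inside $Y$. Since $b^+(Z)>2$, it does not depend on the generic family of metrics.

\begin{prop}[Ruberman]
\label{prop:ruberman}
$D_f(\zeta)=-4D^{w_Y}_Y(\zeta)$, for a suitable homology orientation of $Z$.
\end{prop}

This is~\cite[theorem 3.1]{Ru1} in degree zero and follows from~\cite[theorem 3.4]{Ru2} in general. Those papers take $H_1(Y)=0$, but the gluing argument does not use this. For a long neck, dimension counting shows that each point counted is close to one of the regular irreducible instantons counted by $D^{w_Y}_Y(\zeta)$, joined to a reducible instanton with $p_1=-1$ on $N_0$. The local model in~\cite[lemma 3.2]{Ru1} gives a factor $2$ for each such reducible, and their algebraic number is $-2$.

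Now lift a generic family of metrics and perturbations from the circle to $\RR$. For a spin$^c$ structure $\fs$ on $Z$, let $M^f_\fs$ be the parametrised Seiberg--Witten moduli space over $\RR$. It is compact, because the orbit of $\fs$ is infinite and only finitely many of its members have solutions over $[0,1]$. The class $[M^f_\fs]\in H_*(\cB_\fs)$ is independent of the choices, and it vanishes outside finitely many orbits.

\begin{prop}
\label{prop:swfam}
If $[M^f_\fs]\ne0$, then $c_1(\fs|_{N_0})^2<0$ and $[M_{\fs|_Y}]\neq0$.
\end{prop}

\begin{proof}
Write $c_1(\fs|_{N_0})^2=8k-1$, so that $\dim M^f_\fs=d(\fs|_Y)+2k$. Use data which are constant and generic on $Y$, and stretch the neck. The restrictions of the solutions to $Y$ converge to points of $M_{\fs|_Y}$. The generators of $H^*(\cB_\fs)$ are defined by restriction to $Y$. Hence classes of degree greater than $d(\fs|_Y)$ vanish on $M^f_\fs$, and $[M^f_\fs]=0$ if $k>0$.

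Let $k\le0$. The irreducible solutions on $N_0$ have expected dimension $2k-1<0$ in the family. So for a generic path there are only finitely many solutions on $N_0$, all reducible. At each of them the wall is crossed transversely, and the Dirac operator is injective with cokernel $\CC^{-k}$. The gluing is that of the blow-up formula~\cite[chapter 4]{Ni}, with the parameter cancelling the real obstruction $H^+(N_0)$ as in~\cite{Ru3,BK}. Each reducible gives the zero set, in $M_{\fs|_Y}$, of a section of $-k$ copies of the base point line bundle. Thus $[M^f_\fs]$ is a multiple of $U^{-k}\cap[M_{\fs|_Y}]$.
\end{proof}

\section{Moduli spaces of non-abelian monopoles}
\label{sec:3}

\subsection{The equations}
Fix a metric on $X$ and a spin$^c$ structure, with spinor bundles $S^\pm$, Clifford multiplication $\rho$ and a spin$^c$ connection. We treat two cases together.
\begin{itemize}
\item[(I)] $E$ is a Hermitian bundle of rank two with a fixed connection on $\det E$. We put $G=SU(2)$, $\fg_E=\mathfrak{su}(E)$ and $W^\pm=S^\pm$.
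\item[(II)] $E$ is a Hermitian bundle of rank three. We put $G=U(3)$, $\fg_E=\mathfrak u(E)$ and $W^\pm=S^\pm\otimes(F_1^*\oplus F_2^*\oplus F_3^*)$, where the $F_j$ are Hermitian line bundles with fixed connections.
\end{itemize}
Let $V^\pm=W^\pm\otimes E$. A configuration is a pair $(A,\Phi)$ of class $L^5_1$. Here $A$ is a unitary connection on $E$, with the given determinant in case (I), and $\Phi$ is a section of $V^+$. Gauge transformations take values in $G$. In case (II) we write $\Phi=(\Phi_1,\Phi_2,\Phi_3)$. In case (I) everything depends only on the Clifford module $V^\pm$ and the connection on $\Lambda=\det S^+\otimes\det E$. This Clifford module is determined up to isomorphism by $\Lambda$ and $p_1(\fg_E)$.

Let $\tau(\Phi,\Psi)$ be the orthogonal projection of $\frac12(\Phi\Psi^*+\Psi\Phi^*)$ to the bundle $\rho(\bigwedge^+\otimes\,\fg_E)$ of Hermitian endomorphisms of $V^+$, and put $\tau(\Phi)=\tau(\Phi,\Phi)$. The equations are
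\begin{equation}
\label{eqn:mon}
 D_A\Phi=q'(A,\Phi),\qquad \rho(F_A^+)=\tau(\Phi)-\Omega+q''(A,\Phi).
\end{equation}
Here $F_A$ is the $\fg_E$-component of the curvature. In case (I) we take $\Omega=0$, and in case (II) we take $\Omega=\rho(i\eta)\otimes1$ for a self-dual form $\eta$. The perturbation $q=(q',q'')$ is described below. We have
\begin{equation}
\label{eqn:weitz}
 D_A^*D_A=\nabla_A^*\nabla_A+\rho(F_A^+)+\kappa,\qquad \la\tau(\Phi)\Phi,\Phi\ra=|\tau(\Phi)|^2,
\end{equation}
where $\kappa$ involves only the scalar curvature and the \emph{self-dual} curvatures of the fixed connections.

Suppose that there is a single spinor, that is, we are in case (I) or only one $\Phi_j$ is non-zero. Write it as $(\alpha,\beta)\in E\oplus E$ in a unitary basis of $S^+$. Up to positive constants, the components of $\tau(\Phi)$ are
\begin{equation}
\label{eqn:single}
 \alpha\alpha^*-\beta\beta^*\quad\text{and}\quad\alpha\beta^*,
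\end{equation}
with trace-free parts taken in case (I). So for a single spinor, $\tau(\Phi)=0$ implies $\Phi=0$.

Lowering $c_2(E)$ by one lowers the index of the anti-self-duality operator by $8$ in case (I) and by $12$ in case (II). It raises the real index of $D_A$ by $2$ and by $6$ respectively. In both cases the expected dimension drops by $6$. We need this number to be at least $\dim X+2$, which is the reason for using rank three in case (II).

\subsection{Perturbations}
A {\bf multiplier} is a smooth real-linear endomorphism of $V^+$ which commutes pointwise with $G$. In case (II) the multipliers are the sections of $\End_\CC W^+$. In case (I) there are also conjugate-linear ones. Put $R_A=(\nabla_A^*\nabla_A+1)^{-1}$, acting on sections of $V^+$.

\begin{defn}
A {\bf word} is a gauge equivariant map of the form
$$
 \varphi(A,\Phi)=b_0R_A^2\,b_1R_A^2\cdots R_A^2\,b_k\Phi,\qquad k\ge1,
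$$
where the $b_i$ are multipliers. In case (I), a configuration is {\bf full} if $\Phi\ne0$. In case (II), it is full if $\Phi$ is not a section of $W^+\otimes E'$ for any proper parallel subbundle $E'\subset E$.
\end{defn}

A word is a smooth map from $L^5_1$ to $L^5_2$, with derivatives bounded on bounded sets. By Kato's inequality, $|R_A\xi|\le(d^*d+1)^{-1}|\xi|$. Since $L^2_4\subset L^\infty$, this gives
\begin{equation}
\label{eqn:word}
 \|\varphi(A,\Phi)\|_{L^\infty}\le C\|\Phi\|_{L^2},
\end{equation}
with $C$ independent of $A$ and of $c_2(E)$.

\begin{lem}
\label{lem:span}
If $(A,\Phi)$ is full, then the values of the words span $V^+_y$ for every $y\in X$. If it is not full, they span $V^+_y$ for no $y$.
\end{lem}

\begin{proof}
The second statement is clear. For the first, let $H\subset L^2(V^+)$ be the closed real span of the words and of the sections $b\Phi$. It is invariant under the multipliers and under $R_A^2$. This collection of operators is closed under adjoints, so the orthogonal projection $\Pi$ to $H$ commutes with all of them.

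As $\Pi$ commutes with functions, it acts pointwise. It commutes with $\nabla_A^*\nabla_A$, and hence with $[\nabla_A^*\nabla_A,g]=d^*dg-2\nabla_{A,\operatorname{grad}g}$ for every function $g$. So $\Pi$ is parallel. By the double commutant theorem it lies pointwise in the real span of $G$. In case (I) this span is the quaternions, so $\Pi$ is $0$ or $1$. In case (II), $\Pi$ is the projection to a parallel subbundle of $E$. In both cases fullness gives $\Pi=1$.

Finally, $R_A^2:L^2\to C^0$ is bounded and has dense image. Hence the words span a dense subspace of $C^0(V^+)$.
\end{proof}

In particular, full configurations have trivial stabiliser. A {\bf perturbation} is a finite sum of terms
$$
 (q',q'')=(a\varphi,0)\qquad\text{or}\qquad(q',q'')=(0,\tau(\varphi,\psi)),
$$
where $\varphi,\psi$ are words and $a$ is a smooth section of $\Hom_\CC(W^+,W^-)$. The same formula makes sense for every value of $c_2(E)$. The derivative of a perturbation is compact as a map to $L^5$, so~\eqref{eqn:mon} is Fredholm modulo gauge.

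A {\bf family} over an oriented manifold $P$ is a smooth bundle with fibre $X$, together with all the above data on the fibres, including a perturbation, varying smoothly with $p\in P$. The bundles $W^\pm$ may be twisted by line bundles on $P$. In case (I) the transition maps need only preserve $V^\pm$ and $\Lambda$. The determinant lines of our equations are orientable~\cite{Do}, and we only consider families whose monodromy preserves their orientation. In all orientations we put the directions of $P$ first. A {\bf product family} is one in which the manifold and the bundles are constant.

For transversality we also use infinite sums. Choose perturbations $q_j$ over $P$ whose multipliers and coefficients run through countable dense sets. By lemma~\ref{lem:span}, their values at any full configuration span a dense subspace of the target of~\eqref{eqn:mon}. Let $\cQ$ be the Banach space of sums $\sum t_jq_j$ with $\sum C_j|t_j|<\infty$. By a diagonal argument, we choose the $C_j$ so large that the bounds coming from~\eqref{eqn:word} are summable and the sums converge with all derivatives on bounded sets, locally uniformly in $P$. We call any $\cQ$ obtained in this way from a sequence with the density property {\bf ample}. Its elements are added to the perturbation of the family.

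\subsection{Compactness}
An {\bf ideal monopole of level $l$} consists of a point $p\in P$, a point $\mathbf y\in\Sym^lX$, and a gauge class of solutions of~\eqref{eqn:mon} on the bundle with Chern classes $c_1(E)$ and $c_2(E)-l$. A sequence converges if the parameters converge, the measures $|F_A|^2+8\pi^2\delta_{\mathbf y}$ converge weakly, and the configurations converge modulo gauge in $L^5_1$ on compact sets away from the bubble points of the limit. As for instantons~\cite[section 4.4]{DK}, this defines a metrisable space $\cM(P)$. The same definition applies when $q\in\cQ$ varies as well.

\begin{prop}
\label{prop:compact}
Consider a sequence of ideal monopoles for which $(p,q)\in P\times\cQ$ converges and $\|\Phi\|_{L^2}$ is bounded. Then a subsequence converges. Along it every word converges in $L^5_2$, locally away from the bubble points.
\end{prop}

\begin{proof}
By~\eqref{eqn:word}, $q'$ and $q''$ are bounded in $L^\infty$. By~\eqref{eqn:weitz}, we have in the weak sense
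$$
 \nabla_A^*\nabla_A\Phi+\tau(\Phi)\Phi+(\kappa-\Omega+q'')\Phi=D_A^*q'.
$$
Pair this with $|\Phi|^{2k}\Phi$ and discard the non-negative term containing $\tau$. Moser iteration gives $\|\Phi\|_{L^\infty}\le C(\|\Phi\|_{L^2}+\|q'\|_{L^\infty})$. Thus $\Phi$, $D_A\Phi$ and $F_A^+$ are bounded in $L^\infty$. The Chern--Weil formula then bounds $\|F_A\|_{L^2}$ and the level.

We now apply Uhlenbeck's theorems for connections with bounded $F_A^+$, as in~\cite[section 3]{Kr} (see~\cite{Uh} for the removal of singularities). A subsequence converges modulo gauge, weakly in $L^5_1$, on compact sets away from finitely many points. The limit extends to an $L^5_1$ connection, and the energy lost at each point is $8\pi^2$ times the drop in $c_2$ there. The spinors converge in the same sense. The limiting spinor $\Phi$ and $D_A\Phi$ are bounded, so $\Phi$ also extends in $L^5_1$.

It remains to pass to the limit in the words. Suppose that sections $\xi_n$ are uniformly bounded and converge locally uniformly to $\xi$ away from the bubble points. Then $R_{A_n}\xi_n$ is uniformly bounded, has bounded energy, and is locally bounded in $L^5_2$ away from these points. Any limit $\chi$ has finite energy and solves $(\nabla_A^*\nabla_A+1)\chi=\xi$ away from them. Points have zero capacity, so $\chi=R_A\xi$. By induction all words converge locally uniformly. Hence so does the perturbation, and the limit solves~\eqref{eqn:mon}. The right hand sides of~\eqref{eqn:mon} converge locally uniformly, so the elliptic estimates give strong convergence of the configurations, and then of the words.
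\end{proof}

Thus $\cM(P)$ is locally compact. By lemma~\ref{lem:span}, the full ideal monopoles form an open subset $\cM^*(P)$. Let $n$ be the expected dimension of its top stratum. The stratum of level $l$ has expected dimension $n-6l+4l=n-2l$.

\section{Integration over the moduli spaces}
\label{sec:4}

We use \v Cech cohomology. Its continuity allows us to define a fundamental class on a moduli space which is not regular, as in~\cite{MW}.

\subsection{The fundamental class}

\begin{prop}
\label{prop:int}
For each family there is a linear map $\int_P:H^n_c(\cM^*(P))\to\RR$, invariant under isomorphisms of oriented families, with the following properties.
\begin{enumerate}
\item On an open subset of the top stratum which is cut out transversely, it is ordinary integration.
\item Let $P'\subset P$ be a properly embedded oriented submanifold with Thom class $\theta\in H^*(P,P\setminus P')$. Then $\int_{P'}\alpha=\int_P\theta\alpha$ for $\alpha\in H^*_c(\cM^*(P'))$.
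\item For the family pulled back to $T\times P$, we have $\int_{T\times P}\beta\times\alpha=\int_T\beta\int_P\alpha$. For a covering $P'\to P$, push-forward preserves the integral.
\end{enumerate}
\end{prop}

\begin{proof}
Choose an ample $\cQ$, and let $\mathbb M$ be the space of full ideal monopoles for all $q\in\cQ$. By the Sard--Smale theorem, all strata of the fibre $\mathbb M_q$ are regular for generic $q$. The lower strata then form a closed set of dimension at most $n-2$. So $H^n_c(\mathbb M_q)$ equals $H^n_c$ of the top stratum, which is an oriented $n$-manifold, and we can integrate.

Let $\alpha\in H^n_c(\mathbb M_0)$. By proposition~\ref{prop:compact}, a compact set carrying $\alpha$ has a closed neighbourhood $K\subset\mathbb M$ which is proper over $\cQ$. Let $\partial K$ be its frontier, and use subscripts for the part lying over a subset of $\cQ$. By properness and the continuity of \v Cech cohomology,
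$$
 H^n(K_0,(\partial K)_0)=\varinjlim_B H^n(K_B,(\partial K)_B),
$$
where $B$ runs over the balls around $0\in\cQ$. So $\alpha$ extends over some ball $B$, uniquely after shrinking $B$. This gives classes $\alpha_q\in H^n_c(\mathbb M_q)$ for $q\in B$. We define $\int_P\alpha$ as the integral of $\alpha_q$ for generic $q\in B$.

Over a generic path in $B$, the top stratum is an oriented $(n+1)$-manifold with boundary, and the other strata have dimension at most $n-1$. Stokes' theorem shows that the integral is independent of $q$. It is independent of $K$ by excision. It is independent of $\cQ$ because a direct sum of ample spaces is ample.

Property (1) follows from the implicit function theorem. For (2), the restriction of $\cQ$ to $P'$ is ample. Choose $q$ generic for both $P$ and $P'$. Then $(\theta\alpha)_q=\theta\alpha_q$, and the claim is the usual one for a transverse submanifold of the top stratum. For (3), use perturbations pulled back from $P$.
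\end{proof}

\subsection{Cohomology classes}
Let $\pi:\cX\to\cM^*(P)$ be the tautological bundle with fibre $X$. The bubble points form a closed subset $\cZ\subset\cX$, with finite fibres. Over $\cX\setminus\cZ$ there is a universal bundle, $\mathfrak{su}(\EE)$ in case (I) and $\EE$ in case (II), with a continuous family of connections along the fibres. Local frames for it are provided by the words, by lemma~\ref{lem:span} and proposition~\ref{prop:compact}.

\begin{lem}
\label{lem:mu}
In case (II), $c_1(\EE)$ extends uniquely to $\cX$. In case (I), $-\frac14p_1(\mathfrak{su}(\EE))$ has an extension to $\cX$ which is natural under pull-back and isomorphism of families.
\end{lem}

\begin{proof}
For a sheaf $\mathcal G$ of real vector spaces on $\cM^*(P)$, Verdier duality gives
$$
 H^k_\cZ(\cX;\pi^{-1}\mathcal G)=\Ext^{k-4}(\pi_*\RR_\cZ,\mathcal G).
$$
This vanishes for $k<4$, which proves the first statement. For $k=4$, it says that a class is determined by its residues. The residue at $(m,y)\in\cZ$ is the germ in $\mathcal G_m$ obtained by integrating over a small ball $B$ around $y$, relative to $\partial B$.

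Let $\cC$ be the sheaf of continuous functions on $\cM^*(P)$. Let $\cD^j$ be the sheaf on $\cX$ of currents of degree $j$ along the fibres, depending continuously on the base. By the Poincar\'e lemma, the complex $\RR\to\cD^0\to\cdots\to\cD^4$ is quasi-isomorphic to $\pi^{-1}(\cC/\RR)$ placed in degree one. The Cheeger--Simons construction~\cite{CS} lifts $-\frac14p_1$ to a class
$$
 \hat c\in\mathbb H^4(\cX\setminus\cZ;\ \RR\to\cD^0\to\cdots\to\cD^3),
$$
whose curvature in $\cD^4$ is the Chern--Weil form along the fibres. Adding the point masses $\delta_{\mathbf y}$ extends this form to a section $\nu$ of $\cD^4$ over all of $\cX$. It is continuous by the definition of the topology, since $F_A^+$ does not concentrate.

The obstruction to extending $\hat c$ to a class with curvature $\nu$ lies in $H^4_\cZ(\cX;\pi^{-1}(\cC/\RR))$. The extension is unique if it exists, since $H^3_\cZ=0$. The residue of the obstruction at $(m,y)$ is the germ, modulo constants, of the function
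$$
 m'\mapsto\nu_{m'}(B)-\mathrm{CS}(A_{m'}|_{\partial B}),
$$
where the Chern--Simons integral is taken in a frame depending continuously on $m'$. This function is continuous and integer valued, so its germ is constant. Hence $\hat c$ extends. The image of the extension in $H^4(\cX;\RR)$ is the required class, and naturality follows from uniqueness.
\end{proof}

In case (I), slant products with this class define $\mu(z)\in H^*(\cM^*(P))$ for $z\in\bA(X)$, for any product family. They also define $\mu(\zeta)$ for $\zeta\in\bA(Y)$, for the mapping torus of subsection~\ref{subsec:torus}. Where no bubble lies on a cycle representing $a$, the class $\mu(a)$ is the usual one. In case (II), we write $\bar U$ for the restriction of $c_1(\EE)$ to a base point of $X$.

\subsection{The circle action}
In case (I), let the circle act on $\Phi$ by scalar multiplication. In case (II), let it act on $(\Phi_1,\Phi_2,\Phi_3)$ with weights $(-1,0,1)$. We call a word or a perturbation {\bf invariant} if all its multipliers and coefficients commute with this action. A family is invariant if its perturbation is, and then the circle acts on $\cM^*(P)$.

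For an invariant family, $\cM^*(P)\times_{S^1}S^{2k+1}$ is the moduli space of a twisted family over $P\times\CP^k$. By lemma~\ref{lem:mu}, $\mu(z)$ and $\bar U$ are therefore equivariant classes. Let $u$ be the generator of $H^2(\CP^\infty)$. For $\alpha\in H^{n+2j}_{c,S^1}(\cM^*(P))$ and $k$ large, put
$$
 \la\alpha\ra=\int_{P\times\CP^k}\alpha\,u^{k-j}.
$$
We put $\la\alpha\ra=0$ in degrees of the other parity. By proposition~\ref{prop:int}(2) this does not depend on $k$. Clearly $\la u\alpha\ra=\la\alpha\ra$. Since $u^{k+1}=0$ on $\CP^k$,
\begin{equation}
\label{eqn:low}
 \la\alpha\ra=0\qquad\text{if }\deg\alpha<n.
\end{equation}
Let $\mathcal F\subset\cM^*(P)$ be the fixed set. By the localisation theorem~\cite[section 4]{Qu}, applied to one-point compactifications, the restriction $H^*_{c,S^1}(\cM^*(P))\to H^*_c(\mathcal F)[u]$ becomes an isomorphism after inverting $u$. So there is a unique linear map $\Loc:H^*_c(\mathcal F)\to\RR$ such that
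\begin{equation}
\label{eqn:loc}
 \la\alpha\ra=\Loc(\alpha|_{\mathcal F}).
\end{equation}
Here and below we set $u=1$ when restricting to $\mathcal F$. The map $\Loc$ inherits properties (2) and (3) of proposition~\ref{prop:int}.

\section{Contribution of the reducibles}
\label{sec:5}

In case (I), a {\bf reducible} is a configuration with a parallel splitting $E=L_1\oplus L_2$ and $0\ne\Phi\in\Gamma(S^+\otimes L_1)$. Its {\bf type} is the spin$^c$ structure $\fs=S\otimes L_1$. In case (II), a reducible has a parallel splitting $E=L_1\oplus L_2\oplus L_3$ with $0\neq\Phi_j\in\Gamma(S^+\otimes F_j^*\otimes L_j)$ for each $j$. Its type is the triple $\fs=(\fs_1,\fs_2,\fs_3)$ with $\fs_j=S\otimes F_j^*\otimes L_j$, and we write $\cB_\fs=\prod\cB_{\fs_j}$. We allow reducibles at every level. The type determines the level $l$, and we only consider types with the correct $c_1(E)$ and with $l\ge0$.

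Reducibles are full and are fixed by the circle. In case (I) they are all the full fixed points. For $q=0$, the equations~\eqref{eqn:mon} for a reducible are the Seiberg--Witten equations for $\fs$, or for the three $\fs_j$, perturbed by fixed self-dual forms. An invariant perturbation respects the splitting, so it defines a perturbation of these abelian equations.

For an invariant product family, let $M_\fs(P)\subset P\times\cB_\fs$ be the set of solutions of the abelian equations. Then $M_\fs(P)\times\Sym^lX$ is open and closed in $\mathcal F$. Let $M^\reg_\fs(P)$ be the open subset where the parametrised abelian equations are transverse. It is a manifold, oriented by the homology orientation, and its points are smooth configurations. We impose no condition in the directions normal to the reducibles.

\begin{thm}
\label{thm:univ}
Let $\xi=\mu(z)$ with $z\in\bA(X)$ in case (I), and let $\xi=1$ in case (II). There is a unique class $c_\fs(\xi)\in\prod_jH^j(\cB_\fs)$ such that
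$$
 \Loc(\beta\xi)=\int_{M^\reg_\fs(P)}\beta\,c_\fs(\xi)
$$
for every invariant product family and every $\beta\in H^*_c(M^\reg_\fs(P))$.
\end{thm}

The class is linear in $z$, and it does not depend on the metric, the fixed connections or the perturbation. By uniqueness it is natural under diffeomorphisms covered by isomorphisms of the bundles, up to an overall sign coming from the orientations. For the proof we need to make given configurations into solutions.

\begin{lem}
\label{lem:realise}
Consider an invariant product family over $P$. Let $T$ be a compact manifold, possibly with boundary, and let $(p,b):T\to P\times\cB_\fs$ be a smooth map with values in smooth configurations.
\begin{enumerate}
\item There are invariant perturbations $q(y)$, smooth in $y\in T$, such that $b(y)$ solves the equations at $p(y)$ after adding $q(y)$. Moreover $q(y)=0$ whenever $b(y)$ is already a solution.
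\item There is a finite-dimensional space $\Theta$ of invariant perturbations which maps onto the cokernels of the linearised abelian equations at all these solutions.
\end{enumerate}
\end{lem}

\begin{proof}
Apply the proof of lemma~\ref{lem:span} to one line bundle, its non-zero spinor and the complex-linear multipliers. It shows that the invariant words span the positive spinor bundle of $\fs$, or of each $\fs_j$, at every point. By compactness, finitely many invariant words $\varphi_i$ do so for all $b(y)$ at once. Consider the pointwise linear map
$$
 (a_i,b_{ik})\mapsto\Big(\sum a_i\varphi_i,\ \sum\tau(b_{ik}\varphi_i,\varphi_k)\Big),
$$
where the $a_i$ and $b_{ik}$ commute with the circle. It is a surjection onto the bundle in which the abelian equations take values. Apply its right inverse of minimal norm to the error by which $b(y)$ fails to be a solution. The resulting coefficients are gauge invariant and smooth, and they define $q(y)$. The same surjection realises every smooth section of the target, so (2) follows from compactness of $T$.
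\end{proof}

\begin{proof}[Proof of theorem~\ref{thm:univ}]
By Poincar\'e duality, each invariant product family has a unique class $c_P\in H^*(M^\reg_\fs(P))$ with $\Loc(\beta\xi)=\int\beta c_P$ for all $\beta$. If a family over $P'$ is pulled back by a smooth map $P'\to P$, then $c_{P'}$ is the pull-back of $c_P$. For embeddings and projections this follows from properties (2) and (3) of $\Loc$, and any map factors through its graph.

Let $T$ be a closed oriented manifold and let $g_i:T\to M^\reg_\fs(P_i)$, $i=0,1$, be smooth maps. We claim that
\begin{equation}
\label{eqn:htpy}
 g_0^*c_{P_0}=g_1^*c_{P_1}\quad\text{if the two maps $T\to\cB_\fs$ are homotopic.}
\end{equation}
Choose a smooth homotopy $b(y,t)$ which is constant near $t=0$ and $t=1$. Form a family over $P_0\times P_1\times T\times\RR$ by interpolating between the data of $P_0$, used for $t$ near or below $0$, and those of $P_1$, used for $t$ near or above $1$. Let $p_i(y)\in P_i$ be the parameter of $g_i(y)$. Apply lemma~\ref{lem:realise} to the configurations $b(y,t)$ at the parameters $(p_0(y),p_1(y),y,t)$. After adding $q(y,t)$ and $\Theta$ we have a family over
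$$
 P=P_0\times P_1\times T\times\RR\times\Theta
$$
and a map $g:T\times[0,1]\to M_\fs^\reg(P)$. For $i=0,1$, the subfamily given by $t=i$ and $0\in\Theta$ is pulled back from $P_i$, and $g(\cdot,i)$ is a lift of $g_i$ to its regular locus. Therefore $g_i^*c_{P_i}=g(\cdot,i)^*c_P$, which proves~\eqref{eqn:htpy}.

By lemma~\ref{lem:realise}, any smooth map $b:T\to\cB_\fs$ lifts to a map $g:T\to M^\reg_\fs(T\times\Theta)$. By~\eqref{eqn:htpy}, the class $g^*c_{T\times\Theta}\in H^*(T)$ depends only on the homotopy class of $b$, and it is natural in $T$. There are arbitrarily highly connected maps to $\cB_\fs$ from products of tori and complex projective spaces. Hence these classes are the pull-backs of a unique $c_\fs(\xi)\in\prod_jH^j(\cB_\fs)$.

Finally, for any $P$, the classes $c_P$ and $c_\fs(\xi)$ agree on every closed oriented manifold mapping to $M^\reg_\fs(P)$, again by~\eqref{eqn:htpy}. Such manifolds span the real homology, so the two classes agree.
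\end{proof}

We need only one piece of explicit information about these classes. Suppose that $X$ has an almost complex structure. In case (II), the operator $d_A^*+d_A^+$ on $\mathfrak u(E)$ is then homotopic to $\bar\partial_A^*+\bar\partial_A$ on $\End E$. So the linearised equations, both abelian and non-abelian, are homotopic to complex-linear ones. We use the resulting orientations. For the abelian moduli spaces this amounts to one fixed homology orientation.

\begin{lem}
\label{lem:top}
In case (II), let $X$ be almost complex and let $\fs$ have level $0$. Then the component of $c_\fs(1)$ in $H^0(\cB_\fs)=\RR$ is non-zero, and it depends only on the real classes $c_1(\fs_j)$.
\end{lem}

\begin{proof}
Take a point of some $M^\reg_\fs(P)$. The cokernel of the parametrised non-abelian equations there is a representation of the circle with no fixed vectors. Choose a finite-dimensional space $\Theta'$ of perturbations which maps onto it, is preserved by the circle and has no fixed vectors. Near our point the moduli space over $P\times\Theta'$ is a manifold, with fixed set $M^\reg_\fs(P)$ and some normal bundle $\nu$. Apply proposition~\ref{prop:int}(1) and (2) to the families over $P\times(\Theta'\times_{S^1}S^{2k+1})$, and then the localisation formula for manifolds~\cite{AB}. As in~\cite{GP}, we get $c_P=e(\Theta')/e(\nu)$ near the point, where $e$ is the equivariant Euler class at $u=1$.

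The virtual representation $\nu-\Theta'$ is the moving part of the index. The homotopy to the complex-linear operator is equivariant. The part of that operator associated with $\Hom(L_j,L_i)$ and $F_j^*\otimes L_i$ has weight $j-i$. Its complex index $n_{ij}$ is given by the index theorem in terms of real characteristic classes. So the number in question is $\prod_{i\ne j}(j-i)^{-n_{ij}}$.
\end{proof}

\section{$U(3)$-monopoles and Seiberg--Witten invariants}
\label{sec:6}

\subsection{A compact moduli space}
We work in case (II) with $q=0$. Suppose that $b^+(X)>0$ and $b^-(X)>0$. Fix the metric and the spin$^c$ structure $S$, and let its connection vary in a small bounded set. Norms in this section are $L^2$ norms unless marked otherwise.

\begin{lem}
\label{lem:magnetic}
There is a constant $C$ such that for every $\lambda>0$ there is a Hermitian line bundle $F$, with a connection whose self-dual curvature is bounded pointwise by $C$, for which
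$$
 \|\nabla\xi\|^2\ge\lambda\|\xi\|^2\qquad\text{for all sections $\xi$ of }\End(S^+)\otimes F^k,\quad k=1,2.
$$
\end{lem}

\begin{proof}
Let $\omega_-\ne0$ be an anti-self-dual harmonic form. The integral classes form a lattice in $H^2(X)$. So for every $m$ there is a line bundle with harmonic curvature $-im\omega_-+O(1)$, and its self-dual curvature is bounded. Wedge the identity $d\la\xi,\nabla\xi\ra=\la\nabla\xi\wedge\nabla\xi\ra+\la\xi,F_\nabla\xi\ra$ with $\omega_-$ and integrate. This gives
$$
 m\int_X|\omega_-|^2|\xi|^2\le C'(\|\nabla\xi\|^2+\|\xi\|^2).
$$
Suppose that there were sections $\xi_m$ of norm one with $\|\nabla\xi_m\|^2\le\lambda$, for $m\to\infty$. By Kato's inequality and Rellich's lemma, a subsequence of $|\xi_m|$ would converge in $L^2$ to a function of norm one supported on the zero set of $\omega_-$. This set has measure zero by unique continuation, a contradiction.
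\end{proof}

Take $(F_1,F_2,F_3)=(F^{-1},\CC,F)$. Let $c_1(E)$ be a torsion class and let $c_2(E)=c_2(F_1\oplus F_2\oplus F_3)$. Take $\eta=r\omega$, where $\omega\ne0$ is a self-dual harmonic form. Put $p=\sum_{i<j}(c_1(F_i)-c_1(F_j))^2$. The real index of $D_A$ is $\frac94(c_1(S)^2-\sign X)+2p$, and that of the anti-self-duality operator is $-2p-9(1-b_1+b^+)$. Hence the expected dimension is
\begin{equation}
\label{eqn:dim}
 n=9\,d(S).
\end{equation}

\begin{prop}
\label{prop:U3}
Choose $\lambda$ large, and then $r$ large. Then the space of ideal monopoles is compact, all its points are full, and all fixed points of the circle are reducibles.
\end{prop}

\begin{proof}
Consider a solution at any level. In what follows $C$ is independent of $\lambda$, $r$ and the level. As $\omega$ is closed and $c_1(E)$ is torsion, $\tau(\Phi)-\Omega=\rho(F_A^+)$ is $L^2$-orthogonal to $\Omega$. Integrating~\eqref{eqn:weitz} therefore gives
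\begin{equation}
\label{eqn:energy}
 \|\nabla_A\Phi\|^2+\|\tau(\Phi)-\Omega\|^2\le C\|\Phi\|^2.
\end{equation}
For $i<j$, contract $\Phi_i$ with $\Phi_j$ using the metric of $E$, and divide by $|\Phi|$. This defines a section $\xi_{ij}$ of $\End(S^+)\otimes F^{j-i}$, which we set to zero where $\Phi=0$. It is a gauge invariant Lipschitz function of $\Phi$, homogeneous of degree one, so $|\nabla\xi_{ij}|\le C|\nabla_A\Phi|$.

If all $\xi_{ij}$ vanish at a point, then the $\Phi_j$ take values in mutually orthogonal subspaces of $E$. If also $\tau(\Phi)=0$, then each $\tau(\Phi_j)=0$, and $\Phi=0$ by~\eqref{eqn:single}. By homogeneity we obtain the pointwise inequality
$$
 |\Phi|^2\le C\Big(|\tau(\Phi)|+\sum_{i<j}|\xi_{ij}|^2\Big).
$$
With lemma~\ref{lem:magnetic} and~\eqref{eqn:energy}, this gives $\|\Phi\|^2\le C\|\tau(\Phi)\|_{L^1}+C\lambda^{-1}\|\Phi\|^2$. Fix $\lambda$ so large that the last term can be absorbed. Using~\eqref{eqn:energy} again, $\|\Phi\|^2\le C(r+\|\Phi\|)$. So for $r\ge1$,
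\begin{equation}
\label{eqn:r}
 \|\Phi\|^2\le Cr,\qquad\|\tau(\Phi)-\Omega\|^2\le Cr.
\end{equation}
Compactness follows from proposition~\ref{prop:compact}.

If a solution is not full, then $\tau(\Phi)$ vanishes on a non-zero subbundle of $E$. Then $\|\tau(\Phi)-\Omega\|^2\ge cr^2$ for a fixed $c>0$, which contradicts~\eqref{eqn:r} for large $r$.

At a fixed point the circle acts on $E$ by parallel automorphisms. By fullness the weight decomposition is $E=E_1\oplus E_2\oplus E_3$, with $\Phi_j$ taking values in $E_j$. Suppose that some $E_j$ has rank at least two. Where $\omega\ne0$, write $\Phi_j=(\alpha,\beta)$ in an eigenbasis of $\rho(i\omega)$, with the positive eigenvector first. On $E_j$ the component of $\tau(\Phi)$ along $\rho(i\omega)$ is a positive multiple of $\alpha\alpha^*-\beta\beta^*$. This is non-positive on a vector orthogonal to $\alpha$. So again $\|\tau(\Phi)-\Omega\|^2\ge cr^2$, which is impossible. Hence each $E_j$ is a line bundle, and $\Phi_j\ne0$ by fullness.
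\end{proof}

\subsection{The action of $U$}

\begin{thm}
\label{thm:sw}
If $b^+(X)>1$, then $U\cap[M_\fs]=0$ for every spin$^c$ structure $\fs$ on $X$.
\end{thm}

\begin{proof}
Suppose not, and take a counterexample with $b_1$ minimal. By proposition~\ref{prop:OS}(2), each $U\cap[M_\fs]$ pairs to zero with the ideal generated by $H_1(X)$. So $U\cap[M_\fs]\ne0$ exactly when $d(\fs)=2k>0$ and $\la U^k,[M_\fs]\ra\ne0$. Choose such an $\fs$ and blow up $k$ times. By proposition~\ref{prop:OS}(1) the result is again a counterexample with minimal $b_1$. It has $b^->0$. It also has a spin$^c$ structure with $d=0$, and hence an almost complex structure. We replace $X$ by it.

Let $m\ge1$ be the largest integer such that $U^m\cap[M_\fs]\ne0$ for some $\fs$. Put $N(\fs)=\la U^m,[M_\fs]\ra$, which is zero unless $d(\fs)=2m$. By the previous paragraph, for every $\fs$,
\begin{equation}
\label{eqn:m}
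 U^m\cap[M_\fs]=N(\fs)\,[\mathrm{pt}],\qquad U^{m+1}\cap[M_\fs]=0.
\end{equation}
The real classes $c_1(\fs)$ with $N(\fs)\ne0$ form a finite non-empty set. Choose $S$ with $N(S)\ne0$ such that $c_1(S)$ is a vertex of its convex hull.

Let $\varepsilon\in H^2(X;\ZZ)$ be a torsion class, and consider the compact moduli space of proposition~\ref{prop:U3} with $c_1(E)=\varepsilon$. For a generic connection on $S$, all the abelian moduli spaces which occur are regular. Indeed, varying this connection adds a term $\rho(a)\Phi_j$ to the Dirac equation, with $a$ an arbitrary imaginary $1$-form, and the usual argument by unique continuation applies.

The weights of the circle add up to zero. So on the reducibles $\bar U$ restricts, up to an overall sign, to $U_1+U_2+U_3$, where $U_j$ is the class $U$ of the $j$-th factor. By~\eqref{eqn:dim} the expected dimension is $18m$, while $\bar U^{3m}$ has degree $6m$. Hence~\eqref{eqn:low}, \eqref{eqn:loc} and theorem~\ref{thm:univ} give
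$$
 0=\sum_{\fs}\big\la(U_1+U_2+U_3)^{3m}c_\fs(1),\,[M_{\fs_1}]\times[M_{\fs_2}]\times[M_{\fs_3}]\big\ra.
$$
By~\eqref{eqn:m} only the monomial $(U_1U_2U_3)^m$ contributes, and only the degree zero component $c^0_\fs$ of $c_\fs(1)$. Thus
$$
 \sum_\fs c^0_\fs\,N(\fs_1)N(\fs_2)N(\fs_3)=0.
$$
Write $\fs_j=S+\varepsilon_j$, so that $\varepsilon_1+\varepsilon_2+\varepsilon_3=\varepsilon$. Since $c_1(S)$ is a vertex, every $\varepsilon_j$ in a non-zero term is torsion. Conversely, every triple of torsion classes with sum $\varepsilon$ defines a type of level $0$. By lemma~\ref{lem:top} all these types have the same non-zero $c^0_\fs$. Therefore
$$
 \sum_{\varepsilon_1+\varepsilon_2+\varepsilon_3=\varepsilon}N(S+\varepsilon_1)N(S+\varepsilon_2)N(S+\varepsilon_3)=0,
$$
where the sum is over torsion classes. This holds for every $\varepsilon$. It says that the element $\sum N(S+\varepsilon)[\varepsilon]$ of the real group ring of the torsion subgroup has cube zero. This ring has no non-zero nilpotents, so $N(S)=0$, a contradiction.
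\end{proof}

\begin{rem}
For $b_1=0$, theorem~\ref{thm:sw} says that $X$ has Seiberg--Witten simple type. For $b_1>0$ there can be basic classes with $d(\fs)>0$, as on $K3\#(S^1\times S^3)$. The hypothesis $b^+>1$ is what allows us to choose $S$ before $r$.
\end{rem}

\section{$SO(3)$-monopoles and Donaldson invariants}
\label{sec:7}

Let $b^+(X)>1$, and suppose that $w$ is odd on an embedded sphere. We apply subsection~\ref{subsec:torus} to
$$
 Y=X\#3\CPb,\qquad w_Y=w+e_1+e_2+e_3,
$$
where the $e_i$ are the exceptional classes. Then $Z=X\#N$ with $N=\CP^2\#5\CPb$, and $w_Z$ is characteristic on $N$.

\subsection{The localisation formula}
Let $E\to Z$ have rank two and $c_1(E)=w_Z$. Let $d$ be the dimension of its parametrised instanton moduli space over the mapping torus. Choose a spin$^c$ structure $S$ with $c_1(S)=-w_Z$ on $N$, so that $\Lambda$ is trivial on $N$. Since $b^+(X)>0$, we can choose $S$ on $X$ so that the complex index of $D_A$,
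$$
 n_a=\tfrac14\big(c_1(\Lambda)^2+p_1(\fg_E)-\sign Z\big),
$$
is positive. The diffeomorphism $f$ preserves $\Lambda$ and $p_1(\fg_E)$, so the mapping torus carries families as in case (I). They are oriented, because $f$ preserves the orientation of the instanton moduli spaces and $D_A$ is complex-linear. Their expected dimension is $n=d+2n_a$. Let $c_\fs$ be the classes of theorem~\ref{thm:univ} for $Z$ and these bundles.

\begin{prop}
\label{prop:cob}
For $\zeta\in\bA(Y)$ of degree $d$,
$$
 \pm\tfrac12D_f(\zeta)=\sum_\fs\la c_\fs(\mu(\zeta)),[M^f_\fs]\ra .
$$
The sum is over one representative of each $f$-orbit of types, and the sign does not depend on $\zeta$.
\end{prop}

\begin{proof}
We may suppose that $\zeta=a_1\cdots a_k$ is a product of integral classes. Choose generic metrics and representatives $\cV_i$ defining $D_f(\zeta)$. There are then no reducible instantons at any level. Choose a generic family of connections on $\Lambda$, so that the abelian moduli spaces are regular.

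We arrange next that the Dirac operator is surjective at the finitely many instantons $A$ counted by $D_f(\zeta)$. Its kernel contains some $\Phi\ne0$, because $n_a>0$. As $A$ is irreducible, the proof of lemma~\ref{lem:span} shows that the complex-linear words in $\Phi$ span every fibre of $V^+$. So if the cokernel is non-zero, a suitable small term $a\varphi$ lowers its dimension. After finitely many steps we have a small invariant perturbation $q'$, complex-linear in $\Phi$, for which all these cokernels vanish. It does not change the instantons. As it is small, the abelian moduli spaces stay regular and keep their homology classes.

By~\eqref{eqn:weitz} and~\eqref{eqn:word} we have $\|\tau(\Phi)\|^2_{L^2}\le C\|\Phi\|^2_{L^2}$, and by~\eqref{eqn:single} we have $|\tau(\Phi)|\ge c|\Phi|^2$. So $\|\Phi\|_{L^2}$ is bounded, and the space $\cM$ of ideal monopoles is compact. The complement of $\cM^*$ in it is the space of ideal instantons. The fixed set of $\cM^*$ is compact, since there are no reducible instantons. All orbits of types are infinite, so this fixed set is the disjoint union of the spaces $M^f_\fs\times\Sym^lZ$, one for each orbit. Each of them lifts to the product family over $\RR$. By theorem~\ref{thm:univ}, the right hand side of the statement equals $\Loc(\mu(\zeta))$.

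We now compute this number at the end $\cN=\{0<\|\Phi\|_{L^2}<\epsilon\}$ of $\cM^*$, for small $\epsilon$. A point of $\cN$ with no bubble in $\overline O_i$ is irreducible on $O_i$, since this holds for all ideal instantons. Let $C_i\subset\cN$ be the closed invariant set of points which lie in $\cV_i$ or have a bubble in $\overline O_i$. On $\cN$, the class $\mu(a_i)$ lifts to a class supported on $C_i$ which is the Thom class of $\cV_i$ where there is no such bubble. So $\mu(\zeta)|_\cN$ lifts to a class $\theta$ supported on $C=\bigcap C_i$.

By compactness, $C$ is concentrated near the instantons counted by $D_f(\zeta)$. There the equations and the $\cV_i$ are transverse, and the stabiliser is $\pm1$. Hence $C$ lies in the regular part of the top stratum, and it consists of one punctured ball in $\CC^{n_a}/\pm1$ for each of these instantons. The class $\theta$ is its Thom class, with the multiplicities used in the count.

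It follows that $\mu(\zeta)$ lifts to $H^*_{S^1}(\cM^*,\cN\setminus C)$. Each component of $C$ retracts equivariantly to $\mathbb{RP}^{2n_a-1}$, on which $u^{n_a}=0$. So $u^{n_a}$ lifts to the relative equivariant cohomology of the map $C\to\mathrm{pt}$, and from there to $H^*_{S^1}(\cM^*,C)$. After thickening $C$ to a tubular neighbourhood and shrinking $\epsilon$, the product of the two lifts is a class relative to $\cN$. It defines $\alpha\in H^n_{c,S^1}(\cM^*)$, and~\eqref{eqn:loc} gives $\Loc(\mu(\zeta))=\la\alpha\ra$.

As $\alpha$ has degree $n$, we can compute $\la\alpha\ra$ by forgetting the circle action. The lift of $u^{n_a}$ then becomes the coboundary $\delta\upsilon$ of a class $\upsilon\in H^{2n_a-1}(C)$. Since $u^{n_a}$ is the Euler class of $\CC^{n_a}$, the class $\upsilon$ has integral $1$ on $S^{2n_a-1}$, up to a universal sign, and so integral $\frac12$ on each $\mathbb{RP}^{2n_a-1}$. Therefore $\alpha$ becomes $\pm\delta(\theta\upsilon)$. This class is supported in the regular part of the top stratum, and by proposition~\ref{prop:int}(1) its integral is $\pm\frac12D_f(\zeta)$.
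\end{proof}

\subsection{Dependence on the exceptional classes}
For $t=(t_1,t_2,t_3)$ put $h(t)=t_1e_1+t_2e_2+t_3e_3$.

\begin{prop}
\label{prop:shape}
Let $z\in\bA(X)$ be homogeneous and let $j\ge0$. There are polynomials $p_\epsilon$ in two variables, indexed by $\epsilon\in\{\pm1\}^3$, such that
$$
 D^{w_Y}_Y(z\,h(t)^j)=\sum_\epsilon p_\epsilon(t_1^2+t_2^2+t_3^2,\ \epsilon_1t_1+\epsilon_2t_2+\epsilon_3t_3).
$$
\end{prop}

\begin{proof}
The left hand side vanishes unless we can choose $E$ with $d=\deg z+2j$. In that case, propositions~\ref{prop:ruberman} and~\ref{prop:cob} express it as a finite linear combination of the polynomials
$$
 p_\fs(h)=\la c_\fs(\mu(zh^j)),[M^f_\fs]\ra,
$$
evaluated at $h=h(t)$. The class $c_\fs$ is attached to $Z$ itself and does not involve $f$. So $p_\fs(h)$ is defined for all $h\in H_2(N)$.

Suppose that $[M^f_\fs]\ne0$, and let $K$ be the restriction of $c_1(\fs)$ to $N$. By proposition~\ref{prop:swfam}, $K$ has negative square on $N_0$, and $[M_{\fs|_Y}]\ne0$. By proposition~\ref{prop:OS}(1) and theorem~\ref{thm:sw}, the latter forces $K\cdot e_i=\pm1$ for $i=1,2,3$. In particular $K^2<0$, and $K^\perp\subset H_2(N)$ has signature $(1,4)$.

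By Wall's theorem~\cite{Wa}, every automorphism $g$ of the intersection lattice of $N$ is induced by a diffeomorphism. We may take this to be the identity on a ball and extend it by the identity to $Z$. The extension preserves $\Lambda$ and $p_1(\fg_E)$, so it is covered by an automorphism of $V^\pm$. If $g$ fixes $K$, then the extension also fixes $\fs$ and acts trivially on $H^*(\cB_\fs)$. The naturality of $c_\fs$ gives $p_\fs\circ g=\pm p_\fs$.

The stabiliser of $K$ is an arithmetic subgroup of $O(K^\perp)\cong O(1,4)$. By Borel's density theorem~\cite{Bo}, its Zariski closure contains $SO(K^\perp\otimes\CC)$. This group preserves $p_\fs^2$, and as it is connected it preserves $p_\fs$. Hence $p_\fs$ is a polynomial in $h\cdot h$ and $K\cdot h$. Substituting $h=h(t)$ gives the result.
\end{proof}

\subsection{Proof of theorem~\ref{thm:main}}
By theorem~\ref{thm:FS}, $D^w_X(z)=D^{w+e}_{X\#\CPb}(ze)$. So after blowing up once we may suppose that $w$ is odd on an embedded sphere. Let $z\in\bA(X)$ be homogeneous.

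Let $P(x,t)$ be the part of degree $12$ in $t$ of the series $\prod_{i=1}^3\sigma(t_i)/t_i$. We restrict to the complex cone $t_1^2+t_2^2+t_3^2=0$. There the exponential factors in theorem~\ref{thm:FS} cancel, and
$$
 \tfrac1{15!}D^{w_Y}_Y(z\,h(t)^{15})=t_1t_2t_3\,D^w_X(z\,P(x,t)).
$$
By proposition~\ref{prop:shape}, on the cone this is a linear combination of the powers $(\pm t_1\pm t_2\pm t_3)^{15}$. It is odd in each $t_i$. Antisymmetrising over the sign changes, we see that it is a multiple of the degree $15$ part of $\prod\sinh t_i$. On the cone, that part equals $t_1t_2t_3P(2,t)$. The cone is irreducible, so we may cancel $t_1t_2t_3$. Thus there is a constant $c$ such that
\begin{equation}
\label{eqn:cone}
 D^w_X(z\,P(x,t))=c\,P(2,t)\qquad\text{whenever }t_1^2+t_2^2+t_3^2=0.
\end{equation}

Write $\sigma(t)/t=1+\sum_{k\ge2}s_kt^{2k}$. The classical expansion of $\sigma$ gives
$$
 s_2=-\frac{g_2}{240},\quad s_3=-\frac{g_3}{840},\quad s_4=-\frac{g_2^2}{161280},\quad s_6=\frac1{13!}\Big(\frac{69}8g_2^3-216g_3^2\Big).
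$$
Let $P_1(x)$ and $P_2(x)$ be the values of $P(x,t)$ at the points $(1,i,0)$ and $(1,e^{2\pi i/3},e^{4\pi i/3})$ of the cone. Then
\begin{align*}
 P_1&=2s_6+2s_2s_4-s_3^2=\frac1{13!}\Big(339\,g_2^3-\frac{64800}7\,g_3^2\Big),\\
 P_2&=3s_6-3s_2s_4+3s_3^2+s_2^3=\frac1{13!}\Big(-\frac{4536}5\,g_2^3+\frac{180792}7\,g_3^2\Big).
\end{align*}
The determinant of the four coefficients in brackets is $2501928/7\ne0$. So $g_2^3-27g_3^2$ is a linear combination of $P_1$ and $P_2$, and by~\eqref{eqn:disc} there are constants $a,b$ with $x^2-4=aP_1(x)+bP_2(x)$. Finally~\eqref{eqn:cone} gives
$$
 D^w_X((x^2-4)z)=c\,\big(aP_1(2)+bP_2(2)\big)=0.
$$
This proves the theorem. \qed

\section{Applications}
\label{sec:8}

\subsection{The structure of the Donaldson series}
Put $\mathbb D^w_X(h)=D^w_X((1+\frac x2)\exp h)$ for $h\in H_2(X)$, and let $Q$ be the intersection form. By theorem~\ref{thm:main}, this series determines $D^w_X$ when $b_1=0$, and we can remove the simple type hypothesis from~\cite[theorem 1.7]{KM}.

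\begin{cor}
Let $X$ have $b_1=0$ and odd $b^+>1$. There are finitely many classes $K_i\in H^2(X;\ZZ)$ lifting $w_2(X)$, and non-zero rational numbers $a_i$, such that for every $w$
$$
 \mathbb D^w_X=\exp(Q/2)\sum_i(-1)^{(w^2+K_i\cdot w)/2}a_i\exp(K_i).
$$
If $\Sigma\subset X$ is a connected embedded surface of genus $g$, with $\Sigma^2\ge0$ and non-torsion homology class, then $2g-2\ge\Sigma^2+|K_i\cdot\Sigma|$ for all $i$. \qed
\end{cor}

\subsection{Effective Fukaya--Floer homology}
We use the notation of~\cite[section 5]{Mu1}. Let $\Sigma$ have genus $g\ge1$. The point class acts on the Fukaya--Floer homology $HFF^*_g$ of $\Sigma\times S^1$ through $\hat\beta=-4\mu(x)$. The effective part $\widetilde{HFF}{}^*_g$ is generated by the relative invariants $\phi^w(X_1,z_1e^{tD_1})$ of the manifolds $X_1$ for which $X=X_1\cup(\Sigma\times D^2)$ has $b^+>1$. Mu\~noz proved that $\hat\beta^2-64$ is nilpotent on it.

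\begin{cor}
For every $g\ge1$, we have $\hat\beta^2=64$ on $\widetilde{HFF}{}^*_g$.
\end{cor}

\begin{proof}
The relative invariants of $\Sigma\times D^2$ span $HFF^*_g$, and the pairing on $HFF^*_g$ is non-degenerate~\cite[section 5]{Mu1}. By the gluing theorem~\cite[theorem 3.1]{Mu1}, the pairing of any of them with $(\hat\beta^2-64)\phi^w(X_1,z_1e^{tD_1})$ is a series of Donaldson invariants of $X$ evaluated on multiples of $x^2-4$. These vanish by theorem~\ref{thm:main}.
\end{proof}

\begin{rem}
The hypothesis $b^+>1$ in theorem~\ref{thm:main} cannot be dropped, since $\CP^2$ is not of simple type~\cite{KL}.
\end{rem}

\end{document}
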